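\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{observation}[theorem]{Observation}
\newtheorem*{example*}{Example}

\newcommand{\Om}{\Omega}
\newcommand{\bdry}{\partial\Omega}
\newcommand{\G}{\Gamma}
\newcommand{\g}{\gamma}
\newcommand{\e}{\varepsilon}
\newcommand{\Rb}{\mathbb{R}}
\newcommand{\Zb}{\mathbb{Z}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Hb}{\mathbb{H}}
\newcommand{\Wc}{\mathcal{W}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Pc}{\mathcal{P}}
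\newcommand{\Qc}{\mathcal{Q}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Tc}{\mathcal{T}}
\newcommand{\hil}{\mathrm{d}_\Omega}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}

\begin{document}

\title{Totally Geodesic Hypersurfaces in Hilbert Geometries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a closed strictly convex real projective manifold of dimension at least three which contains infinitely many closed totally geodesic hypersurfaces is an arithmetic hyperbolic manifold. For hyperbolic manifolds, this is due to Margulis--Mohammadi and Bader--Fisher--Miller--Stover. In dimension three, we also prove a Ratner-type theorem: outside the hyperbolic case, every invariant Radon measure on the space of planes is carried by finitely many periodic orbits. The proof combines Bourgain's projection theorem with entropy rigidity for the Hilbert metric.
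\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\Om\subset\Pb(\Rb^{d+1})$ be a \emph{properly convex domain}, that is, a bounded convex open subset of an affine chart. Cross-ratios define the \emph{Hilbert metric} $\hil$ on $\Om$, for which projective segments are geodesics. Following \cite{Islam}, we call $(\Om,\G)$ a \emph{Hilbert geometry} when $\G\leq\PGL_{d+1}(\Rb)$ is a discrete group preserving $\Om$. It is \emph{divisible} if $\Om/\G$ is compact, and \emph{strictly convex} if $\bdry$ contains no segment. When $\Om$ is an ellipsoid, $(\Om,\hil)$ is the real hyperbolic space $\Hb^d$.

Islam \cite{Islam} introduced rank one Hilbert geometries, and Zimmer \cite{Zimmer} proved that an irreducible divisible Hilbert geometry either has rank one or is a symmetric space of higher rank. In the second case $\G$ is arithmetic, by Margulis's theorem. Thus an abundance of flats forces symmetry and arithmeticity. In this paper we prove a rigidity theorem of the same kind inside the rank one class. The role of flats is played by closed totally geodesic hypersurfaces.

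\begin{definition}
Let $(\Om,\G)$ be a divisible Hilbert geometry, and let $\Wc$ be the space of projective hyperplanes that meet $\Om$. We call $W\in\Wc$ \emph{periodic} if its stabilizer $\G_W$ acts co-compactly on $W\cap\Om$. The image of $W\cap\Om$ in $\Om/\G$ is then a \emph{closed totally geodesic hypersurface}. It need not be embedded.
\end{definition}

\begin{example*}
If $\G$ is an arithmetic lattice acting on $\Hb^d$ that is defined by a quadratic form, then every rational hyperplane in $\Wc$ is periodic. These hyperplanes fall into infinitely many $\G$-orbits.
\end{example*}

Non-hyperbolic strictly convex divisible geometries exist in every dimension $d\geq2$. The standard constructions start from totally geodesic hypersurfaces: one bends a hyperbolic manifold \cite{JM} or a Gromov--Thurston manifold \cite{Kapovich}, or one uses reflection groups. Our main result says that, for $d\geq 3$, any non-hyperbolic strictly convex example has only finitely many such hypersurfaces.

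\begin{theorem}[see Section \ref{sec:main}]\label{thm:main}
Suppose $(\Om,\G)$ is a strictly convex divisible Hilbert geometry of dimension $d\geq3$. If $\Om/\G$ contains infinitely many closed totally geodesic hypersurfaces, then $\Om$ is an ellipsoid and $\G$ is an arithmetic lattice in $\mathrm{PO}(d,1)$.
\end{theorem}

The new assertion is that $\Om$ is an ellipsoid. Arithmeticity then follows from the theorem of Margulis--Mohammadi \cite{MM} for $d=3$ and of Bader--Fisher--Miller--Stover \cite{BFMS} in general, which answered a question of Reid and McMullen. We do not assume that $\G$ is isomorphic to a lattice. The statement fails for $d=2$, where every closed geodesic is a hypersurface.

The closest result outside the homogeneous setting is due to Filip--Fisher--Lowe \cite{FFL}. They proved that a closed, real analytic, negatively curved Riemannian manifold of dimension at least three with infinitely many closed totally geodesic hypersurfaces is hyperbolic. They use analyticity to show that all tangent hyperplanes integrate to totally geodesic hypersurfaces, and this forces constant curvature. That approach has no counterpart here. In \emph{every} Hilbert geometry, \emph{every} hyperplane is totally geodesic, so the only information is that some of them close up. Moreover $\bdry$ is not $C^2$ unless $\Om$ is an ellipsoid \cite{Benoist1}.

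\subsection*{Invariant measures}
The three-dimensional case of Theorem \ref{thm:main} comes with a classification of measures. For $\Hb^3$, Ratner's theorem \cite{Ratner} says that an ergodic $\G$-invariant Radon measure on $\Wc$ is either smooth or carried by a periodic orbit. Away from $\Hb^3$, only the second possibility survives.

\begin{theorem}[see Section \ref{sec:entropy}]\label{thm:measure}
Suppose $(\Om,\G)$ is a strictly convex divisible Hilbert geometry of dimension three and $\Om$ is not an ellipsoid. Then there are only finitely many $\G$-orbits of periodic planes, and every $\G$-invariant Radon measure on $\Wc$ is a linear combination of the counting measures on these orbits.
\end{theorem}

\subsection*{Applications}
Every deformation in $\PGL_{d+1}(\Rb)$ of the holonomy of a closed hyperbolic $d$-manifold divides a strictly convex domain \cite{Benoist1,Benoist3}. By Mostow rigidity, for $d\geq3$ this domain is an ellipsoid only if the deformation is trivial. So Theorem \ref{thm:main} gives the following.

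\begin{corollary}
After any non-trivial projective deformation, a closed hyperbolic manifold of dimension at least three has only finitely many closed totally geodesic hypersurfaces. This applies, for instance, to arbitrarily small projective bendings of arithmetic manifolds.
\end{corollary}

The points outside $\overline\Om$ are the hyperplanes that meet the dual domain, which is again strictly convex and divisible. Dey--Douba--Tsouvkas \cite{DDT} recently showed that $\G$ has a dense orbit in the complement of $\Om$ when it meets the stabilizer of an ellipsoid in a Zariski dense subgroup. A closed orbit of a countable group is discrete by Baire's theorem. Hence Theorem \ref{thm:main} and Lemma \ref{lem:periodic}, applied to the dual domain, control the closed orbits without such a hypothesis.

\begin{corollary}
If $(\Om,\G)$ is strictly convex and divisible, $d\geq3$, and $\Om$ is not an ellipsoid, then $\G$ has only finitely many closed orbits in $\Pb(\Rb^{d+1})\setminus\overline\Om$.
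\end{corollary}

Our proof uses strict convexity throughout. It does not cover the non-strictly convex rank one geometries, such as those of \cite{Benoist4,BV}.

\begin{question}
Does Theorem \ref{thm:main} hold for every divisible rank one Hilbert geometry of dimension at least three?
\end{question}

\subsection*{Outline of the paper}
Part \ref{part:prelim} collects preliminaries. Part \ref{part:three} treats $d=3$. Infinitely many periodic orbits produce an invariant measure $m$ on $\Wc$, and we argue in three steps.
\begin{enumerate}
\item The isoperimetric inequality inside each plane shows that $m$ has positive dimension (Section \ref{sec:positive}).
\item A small ball in $\Wc$, viewed from a distant point of one of its planes, is a thin box of about the same volume pointing in a random direction. Bourgain's projection theorem then forces $m$ to have full dimension (Sections \ref{sec:slicing} and \ref{sec:full}).
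\item Intersecting pairs of planes gives an invariant measure on geodesics. We use it to show that the critical exponent of $\G$ is maximal, and conclude by Crampon's entropy rigidity theorem (Section \ref{sec:entropy}).
\end{enumerate}
Part \ref{part:higher} deduces the general case by induction on $d$.

Step (1) is a variant of the isolation estimates proved with Margulis functions in \cite{MO}. Raising the dimension of a measure by projection theorems is a method from homogeneous dynamics, due to Bourgain--Furman--Lindenstrauss--Mozes \cite{BFLM} and developed by Lindenstrauss--Mohammadi \cite{LM} and B\'enard--He \cite{BH}. In particular, Proposition \ref{prop:slicing} is a linear version of the multislicing estimate of \cite{BH}. We prove it in the form that we need.

\part{Preliminaries}\label{part:prelim}

\section{Notation}

Throughout, $(\Om,\G)$ is a strictly convex divisible Hilbert geometry in $\Pb(V)$, where $V=\Rb^{d+1}$ and $d\geq3$. It suffices to prove our theorems for a finite index subgroup. So we assume that $\G\leq\SL(V)$ is torsion-free and preserves a convex cone $\widetilde\Om$ over $\Om$.
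\begin{enumerate}
\item We use the same letter for a linear subspace and its projectivization. Points of $\overline\Om$ are identified with unit vectors in the closure of $\widetilde\Om$.
\item The round metrics on $\Pb(V)$ and on $\Pb(V^*)\supset\Wc$ are denoted by $\rho$, and their balls by $B(\cdot,r)$.
\item The singular values of $\g\in\G$ are $\sigma_1(\g)\geq\dots\geq\sigma_{d+1}(\g)$.
\item We fix a relatively compact Borel fundamental domain $D\subset\Om$ and a point $o\in D$. For $x\in\Om$, the element $\g_x\in\G$ is defined by $x\in\g_xD$. The compact set of hyperplanes that meet $\overline D$ is denoted by $K_0$. Finitely many translates of $K_0$ cover any given compact subset of $\Wc$.
\item The positive constants $c$ and $C$, and those implicit in $\lesssim$ and $\asymp$, may change from line to line. They depend only on $(\Om,\G)$ and on compact sets that have been fixed.
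\end{enumerate}

\section{Strictly convex Hilbert geometries}

\subsection{Known results}
The Hilbert metric is normalized so that ellipsoids have curvature $-1$.

\begin{fact}[Benoist \cite{Benoist1}]\label{fact:benoist}
The space $(\Om,\hil)$ is Gromov hyperbolic with boundary $\bdry$. Each $\g\neq1$ in $\G$ translates along an axis $(\g^-,\g^+)$ and has north-south dynamics on $\overline\Om$. The pairs $(\g^-,\g^+)$ are dense in $\bdry\times\bdry$. Each $\xi\in\bdry$ has a unique unit functional $T_\xi$ that vanishes at $\xi$ and is positive on $\widetilde\Om$, and there is $\beta\geq2$ with
\begin{equation}\label{eq:beta}
T_\xi(\eta)\gtrsim\rho(\xi,\eta)^\beta\qquad\text{for all }\xi,\eta\in\bdry.
\end{equation}
\end{fact}

\begin{fact}[\cite{GW,GGKW}]\label{fact:gap}
The group $\G$ is projective Anosov. That is,
\[
\sigma_1(\g)/\sigma_2(\g)\gtrsim e^{c\,\hil(o,\g o)}\quad\text{and}\quad\sigma_d(\g)/\sigma_{d+1}(\g)\gtrsim e^{c\,\hil(o,\g o)}.
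\]
\end{fact}

\begin{fact}[Crampon \cite{Crampon}]\label{fact:crampon}
The critical exponent
\[
\omega_\G:=\limsup_{R\to\infty}\frac1R\log\#\{\g\in\G:\hil(o,\g o)\leq R\}
\]
is at most $d-1$. Equality holds if and only if $\Om$ is an ellipsoid.
\end{fact}

If $x$ lies in a fixed compact subset of $\Om$, then $Cx\pm v\in\widetilde\Om$ for all unit vectors $v$. This has the following standard consequences.

\begin{observation}\label{obs:harnack}
Let $x$ lie in a fixed compact subset of $\Om$.
\begin{enumerate}
\item If $E\ni x$ is a linear subspace and $\psi\in E^*$ is non-negative on $E\cap\widetilde\Om$, then $\psi(x)\asymp\|\psi\|$.
\item For $\g\in\G$, we have $|\g x|\asymp\sigma_1(\g)$ and $\sigma_1(\g)/\sigma_{d+1}(\g)\asymp e^{2\hil(o,\g o)}$.
\item If $\xi\in\bdry$ and $t\geq0$, then $e^{2\hil(x,[x+t\xi])}\asymp1+t$. If moreover $\xi'\in\bdry$ and $t\rho(\xi,\xi')\leq c$, then $\hil([x+t\xi],[x+t\xi'])\leq1$.
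\end{enumerate}
\end{observation}

\subsection{Periodic hyperplanes}
Two distinct hyperplanes $W,W'$ \emph{cross} if $W\cap W'$ meets $\Om$. In this case we call $W\cap W'$ the \emph{trace} of $W'$ on $W$. A family of subspaces is \emph{locally finite} if only finitely many of them meet each compact subset of $\Om$.

\begin{lemma}\label{lem:periodic}\leavevmode
\begin{enumerate}
\item A hyperplane $W\in\Wc$ is periodic if and only if its orbit is locally finite. In particular, every atom of a $\G$-invariant Radon measure on $\Wc$ is periodic.
\item Two distinct hyperplanes in $\Wc$ that are preserved by the same $\g\neq1$ cross.
\item Two distinct periodic hyperplanes with a common point in $\bdry$ cross.
\item If two periodic hyperplanes $W,W'$ cross, then $W\cap W'$ is a periodic hyperplane of the Hilbert geometry $(W\cap\Om,\G_W)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Both conditions in (1) say that the elements $\g$ with $\g\overline D\cap W\neq\emptyset$ form finitely many cosets $\G_W\g$. In (2), both hyperplanes contain the axis of $\g$. In (3), take a ray in the first hyperplane $W$ that ends at the common point. It stays at bounded distance from the second hyperplane $W'$. So the pair $\g_x^{-1}(W,W')$ takes finitely many values as $x$ runs along the ray, and (2) applies. Part (4) follows from (1).
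\end{proof}

\part{Planes in three-dimensional Hilbert geometries}\label{part:three}

In this part, $d=3$.

\section{Moving along a plane}\label{sec:moving}

\subsection{Hyperbolic metrics}
Fix a smooth $\G$-invariant Riemannian metric on $\Om$. The compact manifold
\[
\{(x,W):W\in\Wc,\ x\in W\cap\Om\}/\G
\]
is foliated by the images of the sections $W\cap\Om$. Each section is a Gromov hyperbolic planar Hilbert geometry. So it has positive bottom of the spectrum \cite{CV}, and its induced Riemannian metric is conformal to a complete hyperbolic metric $h_W$. By Candel's uniformization theorem \cite{Candel}, the conformal factor is a continuous function on the compact manifold above.

Thus the metrics $h_W$ are $\G$-equivariant, vary continuously, and are uniformly bi-Lipschitz to $\hil$. In particular, projective segments in $W$ are uniform quasi-geodesics for $h_W$, and the ideal boundary of $h_W$ is $W\cap\bdry$. Areas and annuli in $W\cap\Om$ always refer to $h_W$.

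\subsection{A random step}\label{subsec:step}
Let $m\neq0$ be a $\G$-invariant Radon measure on $\Wc$. We scale it so that $m\otimes\area$ is a probability measure on $\{(x,W):x\in D\cap W\}$. Choose $(x,W)$ according to this measure. Given $R>0$, choose $y$ uniformly in the annulus in $W\cap\Om$ with center $x$ and radii $R$ and $R+1$.

Modulo $\G$, the law of $(x,y,W)$ is a constant multiple of $m\otimes\area\otimes\area$, restricted to a set that is symmetric in $x$ and $y$. Hence
\begin{equation}\label{eq:stationary}
\g_y^{-1}W\text{ has the same law as }W.
\end{equation}
We write $D_W\g$ for the derivative at $W$ of the action of $\g$ on $\Pb(V^*)$. The random step almost preserves volume.

\begin{lemma}\label{lem:drift}
As $R\to\infty$, we have $\frac1R\log|\det D_W\g_y^{-1}|\to0$ in probability.
\end{lemma}

\begin{proof}
The group $\PSL_2(\Rb)$ acts on the quotient by $\G$ of the space of $h_W$-orthonormal frames of all the sections. Since $m$ is $\G$-invariant, this action preserves the probability measure defined by $m$ and the Haar measures. The function
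\[
J_W(x,y):=\log|\det D_W\g_y^{-1}|-\log|\det D_W\g_x^{-1}|
\]
is $\G$-invariant, additive, and bounded when $\hil(x,y)$ is bounded. By Birkhoff's theorem it has a drift $j(v)$ along the geodesic of almost every frame $v$, and forward and backward averages agree. So rotating $v$ by $\pi$ changes the sign of $j(v)$. On the other hand, $j$ is invariant under the geodesic flow, hence under $\PSL_2(\Rb)$ by the Mautner phenomenon. Thus $j=0$.
\end{proof}

\subsection{The shape of the derivative}
For an invertible linear map $A$ between three-dimensional Euclidean spaces, let $a_1\geq a_2\geq a_3$ be its singular values. Let $u_1,u_2,u_3$ be corresponding orthonormal singular vectors in the source.

\begin{lemma}\label{lem:flags}
Fix $W\in\Wc$ and $x\in D\cap W$, and let $R$ be large. Let $y$ be uniformly distributed in an annulus in $W\cap\Om$ with center $x$ and radii in $[R/2,2R]$. Let $\g\in\G$ be a random element such that $\g^{-1}y$ lies in a fixed compact subset of $\Om$. Then $A:=D_W\g^{-1}$ satisfies:
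\begin{enumerate}
\item $e^{-CR}\leq a_3\leq a_1\leq e^{CR}$ and $\min(a_1/a_2,\,a_2/a_3)\geq e^{cR}$;
\item $\Prob(|\langle u_j,v\rangle|\leq t)\lesssim t^c+e^{-cR}$ for $j\in\{1,3\}$, all unit vectors $v$ and all $t>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The tangent space of $\Pb(V^*)$ at $W$ is $\mathrm{Hom}(W,V/W)$, which we identify with $W$. Up to a scalar, $A$ is then the transpose of $\g\colon\g^{-1}W\to W$. Let $s_1\geq s_2\geq s_3$ be the singular values of the latter map. They are proportional to the $a_j$, and there is an orthonormal basis $(v_j)$ of $\g^{-1}W$ with $\g v_j=s_ju_j$.

(1) Apply Observation \ref{obs:harnack} to $\g$ at the point $\g^{-1}y$, and to $\g^{-1}$ at the point $x$. This gives $s_1\asymp\sigma_1(\g)$ and $s_3\asymp\sigma_4(\g)$. By interlacing, $\sigma_3(\g)\leq s_2\leq\sigma_2(\g)$. Now (1) follows from Fact \ref{fact:gap}.

(2) Let $\xi\in\bdry$ be the endpoint of the projective ray from $x$ through $y$. We first compare $u_1$ and $u_3$ with $\xi$ and $T_\xi$. Since $\g$ stretches the unit vector $\g^{-1}y$ by a factor $\asymp s_1$, we have $\rho(y,u_1)\lesssim s_2/s_1$. Hence
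\begin{equation}\label{eq:u1}
\rho(\xi,u_1)\lesssim e^{-cR}.
\end{equation}
By Observation \ref{obs:harnack}, $T_\xi(y)\asymp e^{-2\hil(x,y)}\asymp s_3/s_1$. So the positive functional $T_\xi\circ\g$ takes a value $\asymp s_3$ at the unit vector $\g^{-1}y$, and therefore has norm $\asymp s_3$. Evaluating it at $v_j$ gives $|T_\xi(u_j)|\lesssim s_3/s_j$. Since $T_\xi(x)\asymp1$, we obtain
\begin{equation}\label{eq:u3}
T_\xi|_W=b\langle u_3,\cdot\rangle+O(e^{-cR})\quad\text{with }|b|\asymp1.
\end{equation}

Next let $\xi_1,\xi_2,\xi_3\in W\cap\bdry$ be pairwise at distance at least $s$, and set $T_i:=T_{\xi_i}|_W$. The matrix $(T_i(\xi_j))$ has zero diagonal, so by \eqref{eq:beta}
\begin{align*}
\det(T_1,T_2,T_3)\det(\xi_1,\xi_2,\xi_3)&=T_1(\xi_2)T_2(\xi_3)T_3(\xi_1)+T_1(\xi_3)T_2(\xi_1)T_3(\xi_2)\\
&\gtrsim s^{3\beta}.
\end{align*}
Both determinants are bounded, so each has absolute value $\gtrsim s^{3\beta}$. It follows that, for a unit vector $v\in W$, each of the sets
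\[
\{\xi\in W\cap\bdry:|\langle\xi,v\rangle|\leq t\},\qquad\{\xi\in W\cap\bdry:|T_\xi(v)|\leq t\}
\]
is covered by two balls of radius $Ct^{1/(3\beta)}$.

Finally, two projective rays from $x$ that end in a ball of radius $s$ stay at bounded distance for a time $\frac12\log(1/s)-C$. By the Morse lemma, the points $y$ of the annulus for which $\xi$ lies in this ball are seen from $x$ within an $h_W$-angle $\lesssim s^c+e^{-cR}$. Together with \eqref{eq:u1} and \eqref{eq:u3}, this proves (2).
\end{proof}

The next lemma lets us use the same random element for all planes in a small ball.

\begin{lemma}\label{lem:dominate}
There is $L>0$ with the following property. For each plane $W_0$ that meets $D$ and each large $R$, there is a finitely supported probability measure $p$ on $\G$ such that:
\begin{enumerate}
\item if $\g$ has law $p$, then $\hil(o,\g o)\leq CR$ and $D_{W_0}\g^{-1}$ satisfies the conclusions of Lemma \ref{lem:flags};
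\item if $\rho(W,W_0)\leq e^{-LR}$, then the random step satisfies
\[
\Prob(\g_y=\g\mid x,W)\leq e^{o(R)}p(\g)\qquad\text{for all }\g\in\G.
\]
\end{enumerate}
The term $o(R)$ is uniform in $W_0$, $W$ and $x$.
\end{lemma}

\begin{proof}
Given $W$, choose $k\in\SO(V)$ with $kW=W_0$ and $\|k-1\|\lesssim e^{-LR}$. If $L$ is large, then $\g_z^{-1}k\g_z=1+o(1)$ for all $z\in W\cap\Om$ within $h_W$-distance $2R$ of $x$. By equivariance and continuity of the hyperbolic metrics, $k$ moves the points of this ball by $o(1)$ and is $(1+o(1))$-bi-Lipschitz on it.

Fix $x_0\in D\cap W_0$. Then $ky$ lies in an annulus about $x_0$ with radii $R\pm o(R)$. Its law has density at most $e^{o(R)}$ with respect to the law of a uniform point $y'$ of that annulus. Moreover $\g_y\in\g_{ky}F$ for a fixed finite set $F\subset\G$. Take $p$ to be the law of $\g_{y'}f$, where $f$ is uniform in $F$.
\end{proof}

\section{Non-atomic measures have positive dimension}\label{sec:positive}

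\begin{definition}
For a Radon measure $m$ on $\Wc$, we write $\dim m\geq\alpha$ if, for all $\e>0$ and all compact $K\subset\Wc$,
\[
\lim_{r\to0}m\{W\in K:m(B(W,r))>r^{\alpha-\e}\}=0.
\]
\end{definition}

Suppose $m$ is $\G$-invariant. Then it is equivalent to ask that $m(B(W,r))\leq r^{\alpha-\e}$ with probability tending to $1$, where $W$ is the random plane of Section \ref{subsec:step}. Indeed, $\G$ acts by bi-Lipschitz maps, and every plane in $K$ meets one of finitely many fixed translates of $D$ in a set of area $\gtrsim1$.

\begin{proposition}\label{prop:positive}
There is $\kappa>0$ such that, for each compact $K\subset\Wc$, all $\G$-invariant Radon measures $m$ and all small $r$ satisfy
\[
(m\otimes m)\{(W,W'):W\in K,\ 0<\rho(W,W')<r\}\lesssim r^\kappa\,m(K_0)^2.
\]
The constants do not depend on $m$. In particular, if $m$ has no atoms, then $\dim m\geq\kappa$.
\end{proposition}

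\begin{proof}
Set $\rho_x(W,W'):=\rho(\g_x^{-1}W,\g_x^{-1}W')$. There is $\Lambda>1$ such that $\rho_y\leq\Lambda\rho_x$ whenever $x,y\in W\cap\Om$ are at $h_W$-distance at most $1$. Choose $r_0>0$ so that $W'$ passes within Hilbert distance $1$ of $x$ whenever $x\in W\cap\Om$ and $\rho_x(W,W')\leq r_0$. For $r\leq r_0$, let $P(r)$ be the $m\otimes m\otimes\area$ measure of
\[
\{(W,W',x):x\in W\cap\Om,\ 0<\rho_x(W,W')\leq r\}/\G.
\]
Then $P(r_0)\lesssim m(K_0)^2$, and the left side of the desired inequality is $\lesssim P(Cr)$. So it suffices to show that
\begin{equation}\label{eq:doubling}
P(\Lambda r)\geq e\,P(r)\qquad\text{for }\Lambda r\leq r_0.
\end{equation}

Consider a pair $W\neq W'$ for which $E:=\{x\in W\cap\Om:\rho_x(W,W')\leq r_0\}$ is non-empty. We define a vector field on the hyperbolic plane $W\cap\Om$, according to the position of the line $W\cap W'$.
\begin{itemize}
\item If the line meets $\bdry$ in two points, let $s$ be the signed distance to the $h_W$-geodesic that joins them. Take $\tanh(s)\nabla s$.
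\item If it meets $\bdry$ in one point, take the gradient of a Busemann function centered at that point.
\item If it misses $\overline\Om$, then $E$ is bounded by strict convexity. Let $s$ be the distance to the circumcenter of $E$. Take $\tanh(s/2)\nabla s$.
\end{itemize}
In each case the vector field has norm at most $1$ and divergence $1$. It depends measurably and equivariantly on $(W,W')$. So the time one maps define a $\G$-equivariant bijection of the triples $(W,W',x)$ which moves $x$ by at most $1$ and multiplies the measure by $e$. This proves \eqref{eq:doubling}. The last assertion follows from Markov's inequality.
\end{proof}

\section{A slicing estimate}\label{sec:slicing}

This section concerns measures on $\Rb^3$ and is independent of Hilbert geometry. Let $N_\delta(E)$ denote the number of $\delta$-balls needed to cover $E$. We use Bourgain's projection theorem in the following form.

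\begin{theorem}[{\cite{Bourgain}, \cite[Theorem 1]{He}}]\label{thm:bourgain}
Given $\alpha\in(0,3)$ and $\kappa>0$, there is $\e_0>0$ such that the following holds for all small $\delta$. Let $E\subset[0,1]^3$ and let $u$ be a random unit vector. Suppose that $N_\delta(E)\geq\delta^{-\alpha+\e_0}$ and that
\[
N_\delta(E\cap B(w,t))\leq\delta^{-\e_0}t^\kappa N_\delta(E),\qquad\Prob(|\langle u,v\rangle|\leq t)\leq\delta^{-\e_0}t^\kappa
\]
for all $t\geq\delta$, all $w$ and all unit vectors $v$. Then, with probability at least $1-\delta^{\e_0}$, every $E'\subset E$ with $N_\delta(E')\geq\delta^{\e_0}N_\delta(E)$ satisfies $N_\delta(\langle u,E'\rangle)\geq\delta^{-\alpha/3-\e_0}$.
\end{theorem}

We deduce that if balls of radius $t$ have mass at most about $t^\alpha$, then a random thin box of volume $r^3$ has mass much smaller than $r^\alpha$.

\begin{proposition}\label{prop:slicing}
Given $\alpha\in(0,3)$ and $\kappa,\tau,C_0>0$, there are $\e,\e'>0$ such that the following holds for all small $r$. Let $\nu$ be a finite measure on $\Rb^3$ and $p$ a finitely supported probability measure on $\GL_3(\Rb)$. Write the singular values of $A$ as $a_j=r^{-\lambda_j}$. Assume that
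\begin{itemize}
\item $|\lambda_j|\leq1/10$, $\lambda_1-\lambda_2\geq\tau$ and $\lambda_2-\lambda_3\geq\tau$ on the support of $p$;
\item $p\{|\langle u_j,v\rangle|\leq t\}\leq C_0t^\kappa$ for $j\in\{1,3\}$, all unit vectors $v$ and all $t\geq r$.
\end{itemize}
Then the set of pairs $(w,A)$ that satisfy the following three conditions has $\nu\otimes p$ measure at most $r^{\e'}\nu(\Rb^3)$:
\begin{enumerate}
\item[(i)] $\nu(B(w,t))\leq r^{-\e}t^\alpha$ for all $t\in[r^2,r^{1/2}]$;
\item[(ii)] $|\lambda_1+\lambda_2+\lambda_3|\leq\e$;
\item[(iii)] $\nu\big(w+A^{-1}B(0,C_0r)\big)\geq r^{\alpha+\e}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Call such pairs \emph{bad}. Call a set of pairs \emph{negligible} if its measure is $O(r^\theta)\nu(\Rb^3)$, where $\theta>0$ depends only on $\e$ and the given constants. In this proof, the constants in $O(\e)$ are absolute.

Round $r^{1+\lambda_3}$, $r^{1+\lambda_2}$ and $r^{1+\lambda_1}$ to powers of $2$, and denote the results by $r^a>r^b>r^c$. There are only $O(|\log r|^3)$ possibilities, so it suffices to treat the bad pairs with given $a,b,c$. By (ii), $a+b+c=3+O(\e)$.

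Let $\Dc_t$ be the partition into dyadic cubes of side $r^t$. For each $A$, let $\Tc$ be the partition into tubes parallel to $u_3$ over a square grid of side $r^b$ with axes $u_1,u_2$. Let $\Sc$ be the partition into slabs of width $r^c$ orthogonal to $u_1$. For partitions $\Pc$ and $\Qc$, define functions of $(w,A)$ by
\[
I(\Pc):=\frac{\log\nu(\Pc(w))}{\log r},\qquad I(\Pc\mid\Qc):=I(\Pc\vee\Qc)-I(\Qc),\qquad I_t:=I(\Dc_t).
\]
Summing over atoms shows that the following two statements hold outside negligible sets.
\begin{itemize}
\item If $\Qc'$ refines $\Qc$, then $I(\Pc\mid\Qc')\leq I(\Pc\mid\Qc)+\e$.
\item If each atom of $\Qc$ meets $O(1)$ atoms of $\Pc$, then $I(\Pc\mid\Qc)\leq\e$.
\end{itemize}

\medskip\noindent\textbf{Step 1.} \emph{Outside a negligible set,}
\begin{equation}\label{eq:sub}
I(\Tc\mid\Dc_a)\geq\tfrac23(I_b-I_a)-\e\quad\text{and}\quad I(\Sc\mid\Dc_b)\geq\tfrac13(I_c-I_b)-\e.
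\end{equation}

For the first inequality, put $j=2$ and $(\Pc,\Dc)=(\Tc,\Dc_b)$, and let $\mu$ be the normalized restriction of $\nu$ to a cube of $\Dc_a$. For the second, put $j=1$ and $(\Pc,\Dc)=(\Sc,\Dc_c)$, and use a cube of $\Dc_b$. Failure means that
\[
\mu(\Pc(w))>r^{-\e}\mu(\Dc(w))^{j/3}.
\]
Suppose this has $\mu\otimes p$ probability $q$. Take three independent samples of $A$, with partitions $\Pc_1,\Pc_2,\Pc_3$. By H\"older's inequality, all three fail at the same $w$ with probability at least $q^3$.

Let $\Delta$ be the absolute value of the determinant of the three vectors $u_3$ if $j=2$, or of the three vectors $u_1$ if $j=1$. By hypothesis, $\Delta\geq r^{\e/4}$ except with probability $O(r^{\kappa\e/8})$. We have
\[
\sum\big(\mu(P_1)\mu(P_2)\mu(P_3)\big)^{1/j}=O(\Delta^{-3}),
\]
where the sum is over the non-empty atoms $Q\cap P_1\cap P_2\cap P_3$ of $\Dc\vee\Pc_1\vee\Pc_2\vee\Pc_3$. For $j=2$, this is the Loomis--Whitney inequality after a linear change of variables. For $j=1$, it holds because $P_1\cap P_2\cap P_3$ meets $O(\Delta^{-3})$ cubes. An atom on which all three samples fail has mass at most $r^{3\e/j}$ times its term in the sum. Hence $q^3=O(r^{\kappa\e/8}+r^{3\e/4})$, which proves \eqref{eq:sub}.

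\medskip\noindent\textbf{Step 2.} \emph{Outside a negligible set, every bad pair satisfies}
\begin{equation}\label{eq:tight}
I_b\leq\alpha b+O(\e),\quad I_c\leq\alpha c+O(\e),\quad I(\Sc\mid\Dc_b)\leq\tfrac\alpha3(c-b)+O(\e).
\end{equation}

Let $\Pc:=\Dc_a\vee\Tc\vee\Sc$. The boxes in (iii) that are centered in a given atom $P$ of $\Pc$ lie in a union $P^+$ of $O(1)$ atoms. The sets $P^+$ have bounded overlap. So $\nu(P)\geq r^\e\nu(P^+)$ outside a negligible set, and (iii) gives $I(\Pc)\leq\alpha+2\e$. On the other hand,
\[
I(\Pc)=I_a+I(\Tc\mid\Dc_a)+I(\Sc\mid\Dc_a\vee\Tc).
\]
The two statements before Step 1 give
\[
I(\Sc\mid\Dc_a\vee\Tc)\geq I(\Sc\mid\Dc_b\vee\Tc)-\e\geq I(\Sc\mid\Dc_b)-2\e.
\]
Using \eqref{eq:sub}, we get
\[
\alpha+O(\e)\geq\tfrac13I_a+\tfrac23I_b+I(\Sc\mid\Dc_b)\geq\tfrac13(I_a+I_b+I_c)-\e.
\]
By (i), $I_t\geq\alpha t-O(\e)$ for $t\in\{a,b,c\}$. Since $a+b+c=3+O(\e)$, all three inequalities in \eqref{eq:tight} follow.

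\medskip\noindent\textbf{Step 3.} \emph{If $\e$ is small, the bad pairs that satisfy \eqref{eq:tight} form a negligible set.}

Let $\delta:=r^{c-b}=O(r^\tau)$. Let $\e_0$ be given by Theorem \ref{thm:bourgain} for $\alpha$ and $\min(\alpha,\kappa)$, and put $\eta:=\e_0/10$. We choose $\e$ so small that each factor $r^{O(\e)}$ below lies between $\delta^{\eta}$ and $\delta^{-\eta}$.

Fix a cube of $\Dc_b$ on which the first inequality of \eqref{eq:tight} holds. Rescale it to $[0,1]^3$ and let $\mu$ be the normalized restriction of $\nu$. Let $E$ be the set of points of this cube that satisfy (i) and the second inequality of \eqref{eq:tight}. The set $E$ does not depend on $A$. Every dyadic $\delta$-cube that meets $E$ has $\mu$-mass between $\delta^{\alpha+\eta}$ and $\delta^{\alpha-\eta}$. For $\delta\leq t\leq1$, a ball of radius $O(t)$ that meets $E$ has $\mu$-mass at most $\delta^{-\eta}t^\alpha$.

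The sets $E$ with $\mu(E)<\delta^\eta$ contribute a negligible set. So assume that $\mu(E)\geq\delta^\eta$. Then
\[
\delta^{-\alpha+2\eta}\leq N_\delta(E)\leq\delta^{-\alpha-\eta},\qquad N_\delta(E\cap B(w,t))\leq\delta^{-4\eta}t^\alpha N_\delta(E),
\]
up to absolute constants. So Theorem \ref{thm:bourgain} applies to $E$ and $u=u_1$.

Given $A$, let $E_A\subset E$ be the set on which the third inequality of \eqref{eq:tight} holds. It is covered by slabs of $\mu$-mass at least $\delta^{\alpha/3+\eta}$, and there are at most $\delta^{-\alpha/3-\eta}$ of these. If $\mu(E_A)\geq\delta^\eta$, then $N_\delta(E_A)\geq\delta^{4\eta}N_\delta(E)$, so $u_1$ lies in the exceptional set of Theorem \ref{thm:bourgain}. Hence $\int\mu(E_A)\,dp(A)\leq\delta^\eta+\delta^{\e_0}$. Summing over the cubes of $\Dc_b$ finishes the proof.
\end{proof}

\section{Positive dimension implies full dimension}\label{sec:full}

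\begin{proposition}\label{prop:full}
If $m$ is a non-atomic $\G$-invariant Radon measure on $\Wc$, then $\dim m\geq3$.
\end{proposition}

\begin{proof}
Let $\alpha$ be the supremum of the $\alpha'$ with $\dim m\geq\alpha'$. By Proposition \ref{prop:positive}, $\alpha>0$. Suppose that $\alpha<3$. Note that $\dim m\geq\alpha$.

For small $r$, we use the random step of Section \ref{subsec:step} with $R:=c_1\log(1/r)$. Here $c_1>0$ is fixed, and is so small that $e^{LR}$ and the factors $e^{CR}$ that we use are at most $r^{-1/10}$.

Cover the set of planes that meet $D$ by balls $B(W_i,r^{3/4})$ centered in that set, such that the doubled balls have bounded overlap. Let $\nu_i$ be the restriction of $m$ to $B(W_i,2r^{3/4})$. We view it as a measure on $\Rb^3$ using the affine chart centered at $W_i$. Let $p_i$ be the measure that Lemma \ref{lem:dominate} associates with $W_i$, and for $\g$ in its support put $A_\g:=D_{W_i}\g^{-1}$. By Lemma \ref{lem:flags}, the law of $A_\g$ satisfies the hypotheses of Proposition \ref{prop:slicing}, with constants that do not depend on $i$ or $r$.

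Let $W\in B(W_i,r^{3/4})$. The set $\g B(\g^{-1}W,r)$ contains $W$ and has diameter at most $e^{CR}r$. So it lies in $B(W_i,2r^{3/4})$. On that ball, $\g^{-1}$ differs from its linearization at $W_i$ by at most $e^{CR}r^{3/2}\leq r$. Since $m$ is invariant, it follows that
\begin{equation}\label{eq:box}
m\big(B(\g^{-1}W,r)\big)\leq\nu_i\big(W+A_\g^{-1}B(0,C_0r)\big)
\end{equation}
for a fixed constant $C_0$.

Take $\e$ and $\e'$ from Proposition \ref{prop:slicing}. Consider the following events for the random step:
\begin{enumerate}
\item[(i)] $m(B(W,2t))\leq r^{-\e}t^\alpha$ for all $t\in[r^2,r^{1/2}]$;
\item[(ii)] $r^{\e/2}\leq|\det D_W\g_y^{-1}|\leq r^{-\e/2}$;
\item[(iii)] $m(B(\g_y^{-1}W,r))\geq r^{\alpha+\e}$.
\end{enumerate}
If all three occur and $W\in B(W_i,r^{3/4})$, then by \eqref{eq:box} the pair $(W,A_{\g_y})$ satisfies the three conditions of Proposition \ref{prop:slicing}. The law of $W$ has bounded density with respect to $m$. So by Lemma \ref{lem:dominate}, all three occur with probability at most
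\[
e^{o(R)}\,r^{\e'}\sum_i\nu_i(\Rb^3),
\]
which tends to $0$ with $r$.

Event (i) has probability tending to $1$. Indeed $\dim m\geq\alpha$, and it is enough to check a slightly stronger bound at the radii $t=r^s$ for finitely many fixed $s$. Event (ii) has probability tending to $1$ by Lemma \ref{lem:drift}. Therefore event (iii) has probability tending to $0$. By \eqref{eq:stationary}, this implies $\dim m\geq\alpha+\e$, a contradiction.
\end{proof}

\section{Entropy rigidity: Proof of Theorem \ref{thm:measure}}\label{sec:entropy}

\begin{proposition}\label{prop:entropy}
If there is a $\G$-invariant Radon measure $m\neq0$ on $\Wc$ with $\dim m\geq3$, then $\Om$ is an ellipsoid.
\end{proposition}

\begin{proof}
We first show that the crossing pairs have positive $m\otimes m$ measure. If not, no two planes in the support of $m$ cross. Fix a compact neighborhood $D'\subset\Om$ of $\overline D$. Let $W,W'\in K_0$ be planes in the support with $\rho(W,W')\geq r$. A functional that defines $W'$ has constant sign on $W\cap\widetilde\Om$. So by Observation \ref{obs:harnack}(1), the sets $W\cap D'$ and $W'\cap D'$ are at distance $\gtrsim r$. Comparing volumes, an $r$-separated set of such planes has $O(1/r)$ elements. This contradicts $\dim m\geq3$.

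Now consider the triples $(W_1,W_2,x)$, where $W_1$ and $W_2$ cross, the line $W_1\cap W_2$ is oriented, and $x\in W_1\cap W_2\cap\Om$. The product of $m\otimes m$ with Hilbert length gives a finite non-zero measure on the quotient by $\G$. This measure is invariant under the flow that moves $x$ along the line.

Fix a small $\e>0$. Let $R$ be large and put $r:=e^{-2R}$. Call a pair $(W_1,W_2)$ \emph{good} if the line $W_1\cap W_2$ meets $D$ and
\[
\rho(W_1,W_2)\geq e^{-\e R},\qquad m(B(W_i,r))\leq e^{\e R}r^3\quad(i=1,2).
\]
For a random triple, $\g_x^{-1}(W_1,W_2)$ is good with probability tending to $1$ as $R\to\infty$. By invariance, the same holds after flowing for time $R$. For $\g\in\G$, let $S_\g$ be the set of good pairs whose image under $\g^{-1}$ is also good. Then
\begin{equation}\label{eq:sum}
\sum_{|\hil(o,\g o)-R|\leq C}(m\otimes m)(S_\g)\geq c_m>0,
\end{equation}
where $c_m$ does not depend on $R$.

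We estimate one term of this sum. Write $\sigma_j=\sigma_j(\g)$, so that $r\asymp\sigma_4/\sigma_1$. By Observation \ref{obs:harnack}(2) and Fact \ref{fact:gap}, $\g D$ lies in a box with sides $\lesssim\sigma_2/\sigma_1$, $\sigma_3/\sigma_1$ and $\sigma_4/\sigma_1$. Moving a good pair by $r$ moves its line by $O(e^{\e R}r)$. So for each pair in the $r$-neighborhood of $S_\g$, the line meets this box enlarged by a factor $Ce^{\e R}$.

The map $(W_1,W_2)\mapsto W_1\cap W_2$ sends the round volume to the rotation invariant measure on lines. By Crofton's formula, the lines that meet a box have measure $\lesssim$ its surface area. Thus the $r$-neighborhood of $S_\g$ has volume $\lesssim e^{2\e R}\sigma_2\sigma_3/\sigma_1^2$. We cover $S_\g$ by products of two $r$-balls centered at an $r$-separated subset of $S_\g$. Each product has mass at most $e^{2\e R}r^6$. Hence
\[
(m\otimes m)(S_\g)\lesssim e^{4\e R}\,\frac{\sigma_2\sigma_3}{\sigma_1^2}.
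\]
Since $S_\g=\g S_{\g^{-1}}$ and $m$ is invariant, the same bound for $\g^{-1}$ gives
\[
(m\otimes m)(S_\g)\lesssim e^{4\e R}\,\frac{\sigma_4^2}{\sigma_2\sigma_3}.
\]
The middle singular values cancel in the geometric mean, so
\[
(m\otimes m)(S_\g)\lesssim e^{4\e R}\sigma_4/\sigma_1\asymp e^{-(2-4\e)R}.
\]
By \eqref{eq:sum}, $\omega_\G\geq2-4\e$. Since $\e$ is arbitrary, Fact \ref{fact:crampon} shows that $\Om$ is an ellipsoid.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:measure}]
By Propositions \ref{prop:full} and \ref{prop:entropy}, the non-atomic part of any invariant Radon measure vanishes. Its atoms are periodic by Lemma \ref{lem:periodic}. It remains to show that there are finitely many periodic orbits.

Suppose there are infinitely many. Let $m_k$ be the counting measure on the first $k$ of them, scaled so that $m_k(K_0)=1$. A subsequence converges to an invariant Radon measure $m$ with $m(K_0)\geq1$. The masses of the atoms of $m_k$ tend to $0$, so the $m_k\otimes m_k$ measure of any compact part of the diagonal tends to $0$. Apply Proposition \ref{prop:positive} to $m_k$ and pass to the limit. For each relatively compact open set $U\subset\Wc$, we get
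\[
(m\otimes m)\{(W,W'):W\in U,\ \rho(W,W')<r\}\lesssim r^\kappa.
\]
So $m$ is non-zero and has no atoms, a contradiction.
\end{proof}

\part{Higher dimensions}\label{part:higher}

In this part, $d\geq3$ is arbitrary.

\section{Traces on a periodic hyperplane}\label{sec:traces}

To lower the dimension, we need a periodic hyperplane on which the others cut out many traces.

\begin{proposition}\label{prop:traces}
Let $\Nc$ be a union of infinitely many $\G$-orbits of periodic hyperplanes. Then there is $W_0\in\Nc$ such that the traces on $W_0$ of the members of $\Nc$ form infinitely many $\G_{W_0}$-orbits.
\end{proposition}

\begin{proof}
Suppose not. Then, by Lemma \ref{lem:periodic}, the traces on each member of $\Nc$ form a locally finite family. Let $\Nc'\subset\Wc$ be the set of accumulation points of $\Nc$. As in the proof of Theorem \ref{thm:measure}, a limit of scaled counting measures gives a $\G$-invariant Radon measure $m\neq0$ supported on $\Nc'$. We reach a contradiction in four steps.

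\medskip\noindent\textbf{Step 1.} \emph{All members of $\Nc$ that cross a given $W\in\Nc'$ have the same trace on $W$.}

Let $W_i\to W$ be distinct members of $\Nc$. Suppose that $W_0\in\Nc$ crosses $W$, with trace $Z$. Then $W_i\cap W_0\to Z$, so local finiteness gives $Z\subset W_i$ for large $i$. Two different traces would span $W$ and force $W_i=W$.

\medskip\noindent\textbf{Step 2.} \emph{No hyperplane in the support of $m$ is crossed by a member of $\Nc$.}

Suppose that $W$ lies in the support and is crossed by $W_0\in\Nc$, with trace $Z$. By local finiteness, all members of $\Nc\cup\Nc'$ near $W$ contain $Z$. Let $\Pc$ be the set of members of $\Nc'$ on which some member of $\Nc$ has trace $Z$. Then $m(\Pc)>0$. By Step 1, $\g\Pc\cap\Pc=\emptyset$ unless $\g$ lies in the stabilizer $\G_Z$.

Infinitely many members of $\Nc$ contain $Z$, and each has a finite $\G_Z$-orbit by Lemma \ref{lem:periodic}(1). So a finite index subgroup $\G'\leq\G_Z$ fixes three points of the projective line of hyperplanes through $Z$, and hence fixes all of them. Therefore
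\begin{align*}
[\G_Z:\G']\,m(K_0)&\geq\sum_{\g\in\G'\backslash\G}m(K_0\cap\g^{-1}\Pc)\\
&=\int_\Pc\#\{\g\in\G'\backslash\G:W'\cap\g\overline D\neq\emptyset\}\,dm(W').
\end{align*}
The integrand is infinite, because $W'\cap\Om$ contains points arbitrarily far from $Z\cap\Om$. This is a contradiction.

\medskip\noindent\textbf{Step 3.} \emph{The measure $m$ has no atoms.}

Suppose that $W$ is an atom. Then $W$ is periodic. Choose distinct $W_i\in\Nc$ converging to $W$. By Step 2 and Lemma \ref{lem:periodic}(3), $W_i\cap W\cap\overline\Om=\emptyset$. We may assume that all the sections $W_i\cap\Om$ lie in the same component $\Om_+$ of $\Om\setminus W$.

Fix a projective ray in $W\cap\Om$, starting at $x$. Let $x_i$ be its first point at distance $1$ from $W_i\cap\Om$. Then $\hil(x,x_i)\to\infty$. Choose $\g_i\in\G_W$ preserving $\Om_+$ such that, along a subsequence,
\[
\g_ix_i\to x'\in\Om,\qquad\g_ix\to\eta\in W\cap\bdry,\qquad\g_iW_i\to W'.
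\]
The section $W'\cap\Om$ is at distance exactly $1$ from $x'$, and at most $1$ from each point of $[x',\eta)$. Hence $W'\neq W$, $W'\cap\Om\subset\Om_+$ and $\eta\in W'$. By Lemma \ref{lem:periodic}(3), $W'$ is not periodic, so $W'\in\Nc'$.

Fix $z\in W'\cap\Om$. For large $i$, the hyperplane $W_i$ strictly separates $z$ from $W\cap\overline\Om$. So it meets the segment $(z,\eta)\subset W'$ in a single point, and these points tend to $\eta$. Thus the $W_i$ have infinitely many different traces on $W'$. This contradicts Step 1.

\medskip\noindent\textbf{Step 4.} \emph{Conclusion.}

Crossing is an open condition. So by Step 2, the hyperplanes in the support of $m$ are pairwise disjoint in $\Om$. By Step 3, they form a lamination with a non-atomic transverse measure. Let $\Tc$ be the dual $\Rb$-tree. It is the quotient of $\Om$ by the pseudo-distance $m\{W:W\text{ separates }x\text{ from }y\}$.

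Some axis of $\G$ meets a leaf transversally, by Fact \ref{fact:benoist}. The corresponding element has positive translation length on $\Tc$, so $\G$ has no global fixed point. All but countably many points of an arc in $\Tc$ correspond to a unique leaf that separates the ends of the arc. So an element that fixes an arc preserves two disjoint leaves, and is trivial by Lemma \ref{lem:periodic}(2).

By Rips theory \cite[Theorem 9.5]{BF}, a finitely presented group that acts on an $\Rb$-tree with trivial arc stabilizers and no global fixed point splits over a finitely generated abelian subgroup. Since $\G$ is torsion-free and hyperbolic, this subgroup $\Lambda$ is trivial or infinite cyclic. The vertex groups have infinite index, so they are fundamental groups of non-compact aspherical $d$-manifolds. The Mayer--Vietoris sequence now embeds $H_d(\G;\Zb/2)\neq0$ into $H_{d-1}(\Lambda;\Zb/2)$, which vanishes because $d\geq3$. This is a contradiction.
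\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

We need two facts about hyperbolic manifolds. The first is the density of an infinite family of closed totally geodesic hypersurfaces \cite{Ratner,MS}. The second is the minimality of horospherical actions \cite{Veech}.

\begin{fact}\label{fact:dense}
Let $\Lambda\leq\SO_0(n,1)$ be a uniform lattice, where $n\geq3$.
\begin{enumerate}
\item Any union of infinitely many discrete $\Lambda$-orbits of unit spacelike vectors in $\Rb^{n,1}$ is dense in the set of unit spacelike vectors.
\item The $\Lambda$-orbit of a non-zero null vector is dense in its half of the light cone.
\end{enumerate}
\end{fact}

We show by induction on $d$ that $\Om$ is an ellipsoid. Arithmeticity then follows from \cite{BFMS}. The case $d=3$ is contained in Theorem \ref{thm:measure}. So let $d\geq4$, and suppose that there are infinitely many orbits of periodic hyperplanes.

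For a periodic $W$, the pair $(W\cap\Om,\G_W)$ is a strictly convex divisible Hilbert geometry of dimension $d-1$. Consider the periodic $W$ for which $W\cap\Om$ is not an ellipsoid. They form only finitely many orbits. Otherwise, Proposition \ref{prop:traces} and Lemma \ref{lem:periodic}(4) would contradict the induction hypothesis.

Let $\Nc$ be the set of periodic $W$ for which $W\cap\Om$ is an ellipsoid. It consists of infinitely many orbits. Choose $W_0\in\Nc$ as in Proposition \ref{prop:traces}, and let $\Nc_0$ be the set of members of $\Nc$ that cross $W_0$. By Fact \ref{fact:dense}(1), their traces are dense among the hyperplanes of $W_0\cap\Om\cong\Hb^{d-1}$.

For $W\in\Nc$, let $q_W$ be the non-degenerate quadratic form on $W$, unique up to scale, that vanishes on $W\cap\bdry$.

\begin{lemma}\label{lem:quadric}
There is a quadratic form $q$ on $V$, unique up to scale, that restricts to a non-zero multiple of $q_W$ for every $W\in\Nc_0\cup\{W_0\}$. It is non-degenerate.
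\end{lemma}

\begin{proof}
Call a finite family in $\Nc$ \emph{transverse} if its defining functionals are linearly independent and it has a common point $x\in\Om$. For such a family, normalize $q_W(x)=-1$. The forms then agree on the pairwise intersections. Take coordinates in which the members are coordinate hyperplanes. Comparing coefficients shows that the forms are the restrictions of one quadratic form on $V$. If there are at least three members, then this form is unique up to scale, because a quadratic form that vanishes on three hyperplanes is zero.

When $\{W_0,W_1,W_2\}$ is transverse, denote the resulting quadric by $Q(W_1,W_2)$. If $\{W_0,W_1,W_2,W_3\}$ is transverse, then uniqueness gives
\[
Q(W_1,W_2)=Q(W_1,W_3)=Q(W_2,W_3).
\]
Let $Z_1,Z_2$ be any two crossing hyperplanes of $W_0\cap\Om$. Their intersection has dimension $d-3\geq1$. By density, some $W_3\in\Nc_0$ meets it transversally inside $\Om$. If the traces of $(W_1,W_2)$ and of $(W_1',W_2')$ are both close enough to $(Z_1,Z_2)$, then
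\[
Q(W_1,W_2)=Q(W_2,W_3)=Q(W_1',W_3)=Q(W_1',W_2').
\]
The space of crossing pairs $(Z_1,Z_2)$ is connected, and the pairs of traces are dense in it. So $Q(W_1,W_2)$ does not depend on $(W_1,W_2)$. This gives $q$.

Suppose that $q$ is degenerate. Its radical is then a single point $z\in\Pb(V)$, which lies on no member of $\Nc_0\cup\{W_0\}$. The quadric $\{q=0\}$ is the union of the lines that join $z$ to $W_0\cap\bdry$. Each $W\in\Nc_0$ meets each of these lines in a point of $\bdry$. By strict convexity, each line contains at most one point of $\bdry\setminus W_0$. So any two members of $\Nc_0$ meet a generic line in the same point, and therefore coincide. This is absurd.
\end{proof}

\begin{lemma}\label{lem:open}
The quadric $Q:=\{q=0\}$ contains a non-empty open subset of $\bdry$.
\end{lemma}

\begin{proof}
Write $V=W_0\oplus\Rb z$, where $z$ is $q$-orthogonal to $W_0$. Then $q(z)\neq0$. By uniqueness, $\G_{W_0}$ preserves $Q$. So after rescaling the matrices, a finite index subgroup $\Lambda\leq\G_{W_0}$ fixes $z$ and acts on $W_0$ as a uniform lattice in $\SO_0(d-1,1)$. For $\varphi\in W_0^*$ and $s\in\Rb$, put
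\[
H(\varphi,s):=\{w+tz:w\in W_0,\ \varphi(w)=st\}.
\]
Choose $H(\varphi_i,s_i)\in\Nc_0$ with traces in distinct orbits, where $\varphi_i$ is unit spacelike and $s_i\geq0$. We may assume that $s_i\to s\in[0,\infty]$. Note that $W\cap\bdry\subset Q$ for every $W$ in the closure of $\Nc_0$ in $\Wc$.

\medskip\noindent\textbf{Case 1:} $s<\infty$. By Fact \ref{fact:dense}(1), the closure of $\Nc_0$ contains $H(\varphi,s)$ for every unit spacelike $\varphi$. For fixed $w\neq0$, the number $\varphi(w)$ takes all real values as $\varphi$ varies. So these hyperplanes cover $\bdry\setminus\{z\}$.

\medskip\noindent\textbf{Case 2:} $s=\infty$. The orbit $\Lambda\varphi_i$ is unbounded and meets a fixed compact set. Generators of $\Lambda$ change norms by a bounded factor. So we may assume that $\|\varphi_i\|\asymp s_i$, and that $\varphi_i/s_i$ converges to a non-zero null vector. By Fact \ref{fact:dense}(2), the closure of $\Nc_0$ in $\Pb(V^*)$ contains $H(\varphi,1)$ for all $\varphi$ in one half of the light cone. Fix such a $\varphi$. For small $\lambda>0$, the hyperplanes $H(\lambda\varphi,1)$ are close to $W_0$, so they lie in $\Wc$. Together they cover a non-empty open subset of $\bdry$.
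\end{proof}

We can now finish the proof of Theorem \ref{thm:main}. Let $U\subset Q$ be a non-empty open subset of $\bdry$. Choose $\g\in\G$ with $\g^\pm\in U$. For large $k$, we have $U\cup\g^kU=\bdry$. Since $\bdry$ is connected, $U\cap\g^kU\neq\emptyset$. So the non-degenerate quadrics $Q$ and $\g^kQ$ have an open subset in common, and hence are equal. Thus $\bdry\subset Q$, and $\Om$ is an ellipsoid.\qed

\begin{thebibliography}{BFMS21}

\bibitem[BFMS21]{BFMS} U.~Bader, D.~Fisher, N.~Miller and M.~Stover, \emph{Arithmeticity, superrigidity, and totally geodesic submanifolds}, Ann. of Math. 193 (2021).

\bibitem[BH24]{BH} T.~B\'enard and W.~He, \emph{Multislicing and effective equidistribution for random walks on some homogeneous spaces}, preprint, 2024.

\bibitem[Ben04]{Benoist1} Y.~Benoist, \emph{Convexes divisibles I}, in: Algebraic groups and arithmetic, Tata Inst. Fund. Res., 2004.

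\bibitem[Ben05]{Benoist3} Y.~Benoist, \emph{Convexes divisibles III}, Ann. Sci. \'Ecole Norm. Sup. 38 (2005).

\bibitem[Ben06]{Benoist4} Y.~Benoist, \emph{Convexes divisibles IV}, Invent. Math. 164 (2006).

\bibitem[BF95]{BF} M.~Bestvina and M.~Feighn, \emph{Stable actions of groups on real trees}, Invent. Math. 121 (1995).

\bibitem[BV23]{BV} P.-L.~Blayac and G.~Viaggi, \emph{Divisible convex sets with properly embedded cones}, arXiv:2302.07177.

\bibitem[Bou10]{Bourgain} J.~Bourgain, \emph{The discretized sum-product and projection theorems}, J. Anal. Math. 112 (2010).

\bibitem[BFLM11]{BFLM} J.~Bourgain, A.~Furman, E.~Lindenstrauss and S.~Mozes, \emph{Stationary measures and equidistribution for orbits of nonabelian semigroups on the torus}, J. Amer. Math. Soc. 24 (2011).

\bibitem[Can93]{Candel} A.~Candel, \emph{Uniformization of surface laminations}, Ann. Sci. \'Ecole Norm. Sup. 26 (1993).

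\bibitem[CV06]{CV} B.~Colbois and C.~Vernicos, \emph{Bas du spectre et delta-hyperbolicit\'e en g\'eom\'etrie de Hilbert plane}, Bull. Soc. Math. France 134 (2006).

\bibitem[Cra09]{Crampon} M.~Crampon, \emph{Entropies of strictly convex projective manifolds}, J. Mod. Dyn. 3 (2009).

\bibitem[DDT26]{DDT} S.~Dey, S.~Douba and K.~Tsouvkas, \emph{On topologically transitive subsets of flag manifolds}, arXiv:2609.37752.

\bibitem[FFL24]{FFL} S.~Filip, D.~Fisher and B.~Lowe, \emph{Finiteness of totally geodesic hypersurfaces}, preprint, 2024.

\bibitem[GGKW17]{GGKW} F.~Gu\'eritaud, O.~Guichard, F.~Kassel and A.~Wienhard, \emph{Anosov representations and proper actions}, Geom. Topol. 21 (2017).

\bibitem[GW12]{GW} O.~Guichard and A.~Wienhard, \emph{Anosov representations: domains of discontinuity and applications}, Invent. Math. 190 (2012).

\bibitem[He20]{He} W.~He, \emph{Orthogonal projections of discretized sets}, J. Fractal Geom. 7 (2020).

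\bibitem[Isl19]{Islam} M.~Islam, \emph{Rank one Hilbert geometries}, arXiv:1912.13013.

\bibitem[JM87]{JM} D.~Johnson and J.~Millson, \emph{Deformation spaces associated to compact hyperbolic manifolds}, in: Discrete groups in geometry and analysis, Progr. Math. 67, 1987.

\bibitem[Kap07]{Kapovich} M.~Kapovich, \emph{Convex projective structures on Gromov--Thurston manifolds}, Geom. Topol. 11 (2007).

\bibitem[LM23]{LM} E.~Lindenstrauss and A.~Mohammadi, \emph{Polynomial effective density in quotients of $\Hb^3$ and $\Hb^2\times\Hb^2$}, Invent. Math. 231 (2023).

\bibitem[MM22]{MM} G.~Margulis and A.~Mohammadi, \emph{Arithmeticity of hyperbolic $3$-manifolds containing infinitely many totally geodesic surfaces}, Ergodic Theory Dynam. Systems 42 (2022).

\bibitem[MO23]{MO} A.~Mohammadi and H.~Oh, \emph{Isolations of geodesic planes in the frame bundle of a hyperbolic $3$-manifold}, Compos. Math. 159 (2023).

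\bibitem[MS95]{MS} S.~Mozes and N.~Shah, \emph{On the space of ergodic invariant measures of unipotent flows}, Ergodic Theory Dynam. Systems 15 (1995).

\bibitem[Rat91]{Ratner} M.~Ratner, \emph{On Raghunathan's measure conjecture}, Ann. of Math. 134 (1991).

\bibitem[Vee75]{Veech} W.~Veech, \emph{Minimality of horospherical flows}, Israel J. Math. 21 (1975).

\bibitem[Zim23]{Zimmer} A.~Zimmer, \emph{A higher rank rigidity theorem for convex real projective manifolds}, Geom. Topol. 27 (2023).

\end{thebibliography}

\end{document}
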